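# Stochastic flows for conservation laws with nonlinear multiplicative noise: existence, failure, and the sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether a scalar conservation law with nonlinear multiplicative noise generates a continuous stochastic flow. For the inviscid Burgers equation it does: the flow is Lipschitz in $L^1$ and continuous in the driving rough path. In general it does not, even for a polynomial flux, one Brownian motion and a smooth compactly supported coefficient. For the flux $|u|^m$, $m\ge2$, a flow exists for every smooth spatially homogeneous noise if and only if $m\le3$. In dimension $d\ge3$, every smooth flux that is not affine in any direction admits a noise for which there is no flow.

## 1. Introduction

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ consider the Itô equation
$$du+\operatorname{div}F(u)\,dt=\sum_{k=1}^N\sigma_k(x,u)\,dW^k .\tag{1}$$
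Throughout, $F\in C^2$, $F''$ has polynomial growth, and $\sigma_k\in C_b^\infty$. When $d=1$ we write $f$ for $F$. Let $\mathcal U_R=\{u:\|u\|_\infty\le R\}$, with the $L^1$ distance.

For each datum $u_0$, equation (1) has a unique entropy solution, defined outside a null set that depends on $u_0$. A *continuous flow* is a choice of versions $S_t(W,u_0)$ such that, for almost every $W$, the map $u_0\mapsto S_\cdot(W,u_0)$ is continuous from each $\mathcal U_R$ to each $C([0,T];L^1)$. Such a flow is needed to treat (1) as a continuous random dynamical system. Kolmogorov's criterion does not supply one, because the space of data is infinite dimensional.

### Previous results

Well-posedness and $L^1$ contraction *in expectation* were developed in [FN, DV, CDK, BVW, BM]. Pathwise theories cover:

* additive noise [EKMS], including fractional noise [SS];
* affine noise, combined with transport noise (Friz–Gess [FG]);
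* noise in the flux [LPS, GS].

For nonlinear diffusions, Fehrman and Gess constructed flows for conservative noise and for linear multiplicative noise [FeG]. Hofmanová [Ho] combines a rough flux with nonlinear forcing, but the forcing is an Itô integral and the contraction holds in expectation. Flows were recently constructed for the Allen–Cahn equation [AC] and for kinetic equations [Ki]. Failure of the flow property is classical for stochastic delay equations [Mo].

To our knowledge, for (1) with $\sigma$ nonlinear in $u$, neither a flow theorem nor a counterexample was known, even for Burgers' equation.

### New results

For $d=1$ we use two alternative hypotheses.

* **(A)** $0<\inf f''\le\sup f''<\infty$.
* **(B)** $f$ is convex and the $\sigma_k$ do not depend on $x$.

**Theorem 1 (flows).** *Let $d=1$. Assume (A), or assume (B) and*
$$|\{u\in I:f''(u)\le\lambda\}|\le C_I\lambda\quad\text{for all }\lambda>0\text{ and all compact }I.\tag{2}$$
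*Then (1) has a continuous flow, defined on a shift-invariant set of two-sided Wiener paths of full measure. On this set, for all $s,t\ge0$ and $u_0,v_0\in\mathcal U_R$,*
$$S_{s+t}(W,u_0)=S_t\big(W_{s+\cdot}-W_s,\,S_s(W,u_0)\big),$$
$$\sup_{t\le T}\|S_t(W,u_0)-S_t(W,v_0)\|_1\le C\|u_0-v_0\|_1^\vartheta .$$
*Here $C,\vartheta>0$ depend on $W,T,R$. One can take $\vartheta=1$ under (A), and under (B) if $1/f''\in L^\gamma_{\rm loc}$ for some $\gamma>1$.*

For a smooth path $X$, consider the Kruzhkov solution of
$$\partial_tu+\operatorname{div}F(u)=\sum_k\sigma_k(x,u)\dot X^k.\tag{3}$$
Let $\mathscr C^\alpha$ be the space of geometric rough paths on $[0,1]$, that is, the completion of smooth paths in the inhomogeneous $\alpha$-Hölder rough path metric $\varrho_\alpha$.

**Theorem 2 (rough signals).** *Let $d=1$ and $0<\alpha<1$. Assume (A), or assume (B) and $(f'')^{1-1/\alpha}\in L^1_{\rm loc}$. Then the solution map of (3) has a unique continuous extension $\mathcal U_R\times\mathscr C^\alpha\to C([0,1];L^1)$. It is Lipschitz in $u_0$, uniformly on bounded subsets of $\mathscr C^\alpha$.*

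**Theorem 3 (no flow).** *Let $d\ge1$ and $q>1$. Suppose that, for some $\mathbf n\in\mathbb R^d$ and $u_*\in\mathbb R$, the function $\mathbf n\cdot F$ is not affine and*
$$|\mathbf n\cdot F''(u)|\le C|u-u_*|^{q-1}\quad\text{near }u_*.$$
*Take $N=1$. There are $\sigma=\sigma(u)\in C_c^\infty(\mathbb R)$, numbers $t_*,R>0$, and a countable relatively compact set $\mathcal D\subset\mathcal U_R$ with the following properties.*

1. *If $q>2$, then almost surely, for every $t\in(0,t_*]$, the solution map $u_0\mapsto u(t)$ of (1) is not uniformly continuous on $\mathcal D$. Hence (1) has no continuous flow.*
2. *Let $B$ be a fractional Brownian motion with Hurst index $H<1-1/q$. Almost surely, for every $t\in(0,t_*]$ and all smooth $X^n\to B$ uniformly, the time-$t$ solution maps of (3) do not converge pointwise on $\mathcal D$ to a uniformly continuous map. Hence the conclusion of Theorem 2 fails for every $\alpha<1-1/q$.*

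**Corollary 4.**

1. *For $d=1$ and $f=|u|^m$, $m\ge2$, equation (1) has a continuous flow for all $x$-independent $\sigma_k\in C_b^\infty$ if and only if $m\le3$.*
2. *For the same flux and one fractional Brownian motion, there is a pathwise Lipschitz solution map for every such $\sigma$ if $m<1+\frac1{1-H}$. For some $\sigma$ there is no continuous one if $m>1+\frac1{1-H}$.*
3. *Let $d\ge3$ and $F\in C^4$, with no $\mathbf n\cdot F$ affine for $\mathbf n\ne0$. Then (1) has no continuous flow for some $\sigma\in C_c^\infty(\mathbb R)$.*

*Proof.* For $|u|^m$, condition (2) holds when $m\le3$, Theorem 2 applies when $(m-2)(1/\alpha-1)<1$, and Theorem 3 applies with $q=m-1$. A scalar fractional Brownian path lies in $\mathscr C^\alpha$ for all $\alpha<H$. This gives 1 and 2. For 3, choose $\mathbf n\neq0$ orthogonal to $F''(0)$ and $F'''(0)$, and take $q=3$. ∎

We do not decide the case $f=u^3$, or that of a generic flux in dimension two.

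### Method

Our method has a parallel in the approach of Biswas and Majee [BM], which refines that of Feng and Nualart [FN]. They test the noise weakly in time, against a mollifier $\rho_\tau$ supported in the past. They isolate the interaction of the noise with a *pair* of solutions in one inequality, the strong entropy condition. This is proved on regular approximations and passed to the limit. Its error term vanishes in expectation as $\tau\to0$.

Proposition 6 is a loose pathwise analogue of that condition. We mollify at a scale $\tau>0$, let it depend on the value of the solution, and put the mollification error into the weight of a two-point entropy. Shocks dissipate this entropy, and Oleinik's inequality limits its production in rarefactions.

Weighted $L^1$ distances are familiar from [BLY], and changing variables by the flow of the noise is standard, as in [FG].

## 2. Preliminaries

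We work on $[0,1]$; longer times follow by composition. We use four known results.

**(F1) Entropy solutions.** An entropy solution is an adapted process with continuous $L^1$ paths, with $\mathbb E\sup_t\|u(t)\|_p^p<\infty$ for all $p<\infty$, such that almost surely
$$\begin{aligned}\int\beta(u_0)\psi(0)\,dx&+\iint\Big(\beta(u)\psi_t+F^\beta(u)\cdot\nabla\psi+\tfrac12\beta''(u)\sum_k\sigma_k^2\,\psi\Big)dx\,dt\\&+\sum_k\iint\beta'(u)\sigma_k\psi\,dx\,dW^k\ge0 .\end{aligned}\tag{4}$$
Here $\beta$ is smooth and convex with polynomially growing derivatives, $(F^\beta)'=\beta'F'$, and $0\le\psi\in C_c^\infty([0,1)\times\mathbb T^d)$. This is the weak-in-time form of [BM]. For continuous paths it is equivalent to the strong-in-time and kinetic forms. By [DV], for bounded data the solution exists, is unique, is the vanishing viscosity limit, and satisfies $\mathbb E\|u(t)-v(t)\|_1\le\|u_0-v_0\|_1$.

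**(F2) Splitting [KS].** Let $N=1$, $\sigma\in C_c^\infty(\mathbb R)$ and $u_0\in L^\infty\cap BV$. On a time grid, alternate the deterministic entropy semigroup with the flow of $du=\sigma(u)dW$. As the mesh tends to zero, these approximations converge to the entropy solution in $L^1(\Omega\times(0,1)\times\mathbb T^d)$.

The weighted spaces of [KS] contain periodic data, and the solution there is also the vanishing viscosity limit. The flux may be truncated to fit their hypotheses, because all values stay in a fixed interval.

**(F3) Rough flows [FV, Chapters 10–11].** Let $X,Y$ be smooth, with $\alpha$-Hölder rough path norms at most $K$. Let $\Phi_t(x,\xi)$ solve $d\Phi=\sigma(x,\Phi)dX$, $\Phi_0=\xi$, and let $\Psi$ be the flow for $Y$. With $\omega(\tau)=\tau^\alpha$ and $C=C(\sigma,\alpha,K)$,
$$\|\Phi_t-\xi\|_{C_b^4}+\|1/\partial_\xi\Phi_t\|_\infty\le C,\qquad\|\Phi_t-\Phi_s\|_{C_b^4}\le C\omega(|t-s|),\tag{5}$$
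$$\eta:=\sup_t\|\Phi_t-\Psi_t\|_{C_b^1}\le C\varrho_\alpha(X,Y).$$
For $\frac13<\alpha<\frac12$ one also has
$$\|\Phi_t-\Phi_s-\sigma(\cdot,\Phi_s)(X_t-X_s)\|_{C_b^4}\le C|t-s|^{2\alpha}.\tag{6}$$
These are the usual estimates, applied to the system for $\Phi$ and its derivatives. If in addition $|X_t-X_s|\le K\omega_*(|t-s|)$, where $\omega_*(\tau)=\sqrt{\tau\log(e/\tau)}$, then (6) shows that (5) holds with $\omega=\omega_*$.

**(F4) Characteristics [D].** Let $d=1$, let $f$ be smooth with $f''>0$, and let $u$ be a $BV$ entropy solution of (3) starting at time $s$. From each $(t,x)$ there is a backward solution of
$$x'=f'(w),\qquad w'=\sigma(x,w)\dot X,\qquad w(t)=u(t,x-).$$
It satisfies $w(r)=u(r,x(r)\pm)$ for $s<r<t$, and $u(s,x(s)-)\le w(s)\le u(s,x(s)+)$. Characteristics from different points do not meet at times $r>s$.

### Labels and Oleinik's inequality

Through Section 5, $d=1$ and (A) or (B) holds. Constants $C$ depend only on $f,\sigma,\alpha,K,R$.

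Call a bounded function *regular* if its distributional derivative is at most $L$ for some $L\ge1$. Its total variation on $\mathbb T$ is then at most $2L$. Regular functions are dense in $\mathcal U_R$.

Define the *label* $\xi$ of a solution of (3) by $u(t,x)=\Phi_t(x,\xi(t,x))$. Suppressing $(t,x)$, put
$$a(\xi,\zeta)=\int_0^1f'\big(\lambda\Phi(\xi)+(1-\lambda)\Phi(\zeta)\big)d\lambda,\qquad b(\xi)=-f'(\Phi)\frac{\partial_x\Phi}{\partial_\xi\Phi}.$$
Under (B), put $G_t(\xi)=\int_0^tf'(\Phi_r(\xi))\,dr$. Then $G_t-G_s$ is nondecreasing for $t\ge s$.

We shall often use the following observation: if $G,\hat G$ are nondecreasing and $\partial_x(G+\hat G)(\xi)\le1$, then $\partial_xG(\xi)\le1$.

**Lemma 5.** *Let $X$ be smooth and let $u_0\in\mathcal U_R$ be regular with constant $L$. Then $|\xi|\le C$ and $\partial_x\xi\le CL$. Under (A), $\partial_x\xi(t)\le C/t$. Under (B), $|\xi|\le R$, and for nondecreasing $G\in C^1$ and $t\ge s$,*
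$$\partial_xG(\xi(s))\le1\ \Longrightarrow\ \partial_x(G+G_t-G_s)(\xi(t))\le1.\tag{7}$$
*This also holds for solutions started at time $s$ from a regular label in $\mathcal U_R$.*

*Proof.* For fixed $X$, solutions depend continuously on $f$, and the conclusions are closed under $L^1$ limits. So we may assume that $f$ is smooth with $f''>0$.

In labels, characteristics solve $x'=f'(\Phi(x,z))$, $z'=b(z)$. A regular datum has no upward jumps, so by (F4) they start at its continuity points, with its value there. By ODE uniqueness, distinct characteristics therefore do not meet at the initial time either.

Under (A), $|b(z)|\le C(1+|z|)$, which bounds the labels. Take two characteristics with $x_1<x_2$. Then
$$(x_2-x_1)'=k\,(z_2-z_1)+O(x_2-x_1),\qquad|(z_2-z_1)'|\le C(|z_2-z_1|+x_2-x_1),$$
with $k=k(t)\ge1/C$. The slope $p=(z_2-z_1)/(x_2-x_1)$ thus satisfies $p'\le C-p^2/C$ and $p(0)\le L$. Hence $p(t)\le C\min(L,1/t)$.

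Under (B), $b=0$, so $z_i$ is constant and $x_i(t)=x_i(s)+(G_t-G_s)(z_i)$. Substituting in $G(z_2)-G(z_1)\le x_2(s)-x_1(s)$ gives (7). The choice $s=0$, $G=\mathrm{id}/L$ gives $\partial_x\xi\le L$. ∎

These solutions are $BV$ in $(t,x)$. Write $\tilde D$ for the diffuse (non-jump) part of a derivative. The $BV$ chain rule [AFP, §3.10] gives
$$\tilde D_t\xi+f'(\Phi(\xi))\,\tilde D_x\xi=b(\xi)\,dt\,dx.\tag{8}$$
At $\mathcal H^1$-almost every jump point, the left and right traces satisfy $\xi^->\xi^+$, and the speed is $a(\xi^-,\xi^+)$. In particular,
$$\|\xi(t)-\xi(s)\|_1\le CL|t-s|.\tag{9}$$

## 3. A pathwise strong entropy inequality

Let $I=[-C,C]$, with $C\ge1$, contain all labels. Let $\omega$ be either of the two moduli above, and assume (5).

**Proposition 6.** *Let $\xi,\zeta$ be the labels of solutions with regular data, driven by smooth paths $X,Y$ with flows $\Phi,\Psi$. Let $\mu:I\to(0,1]$ be continuous and put $\tau=\omega^{-1}\circ\mu$. Suppose that, as measures on $(s,t)\times\mathbb T$,*
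$$\mu(\xi)\tilde D_x\xi\le M,\qquad\mu(\zeta)\tilde D_x\zeta\le M,\tag{10}$$
*with a constant $M\geq 0$. Then $\Delta(r)=\int|\Phi_r(x,\xi(r,x))-\Phi_r(x,\zeta(r,x))|\,dx$ satisfies*
$$\Delta(t)\le\exp\Big\{C\max\mu+C(t-s)\Big(1+M+\int_I\frac\mu\tau\Big)\Big\}\Big(\Delta(s)+C\eta\sup_r\big(1+\mathrm{TV}\,\zeta(r)\big)\Big).$$

*Proof.* **Step 1: the entropy.** For now, regard $\xi,\zeta\in I$ as independent variables. Put $u=\Phi(\xi)$, $v=\Phi(\zeta)$, and
$$\Lambda=\log\int_0^1\partial_\xi\Phi(\lambda\xi+(1-\lambda)\zeta)\,d\lambda,$$
so that $u-v=e^\Lambda(\xi-\zeta)$. By (5), $\Lambda$ is bounded in $C^3_{x,\xi,\zeta}$ and has time modulus $C\omega$ in that space. Extend it by zero to negative times.

As in [BM], let $\rho_\tau$ be a standard mollifier supported in $[-\tau,0]$, and write $g^{[\tau]}(r)=\int\rho_\tau(r')g(r+r')dr'$. If $g$ has modulus $C\omega$, then
$$|g-g^{[\tau]}|\le C\omega(\tau),\qquad|\partial_rg^{[\tau]}|\le C\omega(\tau)/\tau.$$
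Let $\tau_0$ be the value of $\tau$ at a minimum point of $\mu/\tau$. Define
$$\begin{aligned}\Lambda^\flat(\xi,\zeta)={}&\Lambda^{[\tau_0]}(0,0)+\int_0^\xi\Lambda_\xi^{[\tau(y)]}(y,0)\,dy+\int_0^\zeta\Lambda_\zeta^{[\tau(z)]}(0,z)\,dz\\&+\int_0^\xi\!\!\int_0^\zeta\Lambda_{\xi\zeta}^{[\tau(y)\wedge\tau(z)]}(y,z)\,dz\,dy .\end{aligned}$$
Without the mollifications, the right side equals $\Lambda$. Since $\omega$ is increasing, it follows that
$$|\Lambda-\Lambda^\flat|\le C\max\mu,\quad|\partial_\xi(\Lambda-\Lambda^\flat)|\le C_0\mu(\xi),\quad|\partial_\zeta(\Lambda-\Lambda^\flat)|\le C_0\mu(\zeta).$$

Set $P=\Lambda^\flat-C_0\int_\zeta^\xi\mu$ and $\theta=\Lambda-P$. Then $P$ is $C^1$, and
$$|\theta|\le C\max\mu,\qquad0\le\theta_\xi\le C\mu(\xi),\qquad0\le-\theta_\zeta\le C\mu(\zeta),\tag{11}$$
$$|P|+|P_x|+|P_\xi|+|P_\zeta|\le C,\qquad|P_r|\le C\int_I\mu/\tau.\tag{12}$$
For the last bound, note that the value of $\omega(\tau)/\tau$ at $\tau(y)\wedge\tau(z)$ is at most the sum of its values at $\tau(y)$ and $\tau(z)$.

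Our entropy and its flux are
$$\Gamma=(\xi-\zeta)^+e^P=(u-v)^+e^{-\theta},\qquad Q=a\Gamma=\mathbf 1_{u>v}\,(f(u)-f(v))\,e^{-\theta}.$$
Now substitute the two labels. We estimate the measure $\mathfrak m=D_r[\Gamma]+D_x[Q]$.

**Step 2: the diffuse part.** Both $\Gamma$ and $Q$ are products of $(\xi-\zeta)^+$ and a $C^1$ function. Also $\tilde D(\xi-\zeta)^+=\mathbf 1_{\xi>\zeta}\tilde D(\xi-\zeta)$, so the chain rule applies.

Use (8) for both labels. Replacing $\Psi$ by $\Phi$ in the equation for $\zeta$ costs at most $C\eta(dr\,dx+|\tilde D_x\zeta|)$. Up to this error, the diffuse part of $\mathfrak m$ is the restriction to $\{\xi>\zeta\}$ of
$$\big(\Gamma_r+Q_x+\Gamma_\xi b(\xi)+\Gamma_\zeta b(\zeta)\big)dr\,dx+\big(Q_\xi-f'(u)\Gamma_\xi\big)\tilde D_x\xi+\big(Q_\zeta-f'(v)\Gamma_\zeta\big)\tilde D_x\zeta .$$
On this set $\Gamma_r=P_r\Gamma$ and $|Q_x|\le C\Gamma$. Since $b$ is Lipschitz,
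$$\Gamma_\xi b(\xi)+\Gamma_\zeta b(\zeta)=e^P\big(b(\xi)-b(\zeta)\big)+\Gamma\big(P_\xi b(\xi)+P_\zeta b(\zeta)\big)\le C\Gamma.$$
Convexity gives $f'(v)\le a\le f'(u)$. By (11),
$$Q_\xi-f'(u)\Gamma_\xi=\theta_\xi\,(f'(u)-a)\,\Gamma\in[0,C\mu(\xi)\Gamma],$$
$$Q_\zeta-f'(v)\Gamma_\zeta=-\theta_\zeta\,(a-f'(v))\,\Gamma\in[0,C\mu(\zeta)\Gamma].$$
By (10), the last two terms therefore contribute at most $CM\Gamma\,dr\,dx$.

**Step 3: the jumps.** For $c\in\mathbb R$ put $g(u)=f(u)-cu$ and
$$Q^c=Q-c\Gamma=\mathbf 1_{u>v}\,(g(u)-g(v))\,e^{-\theta}.$$
Along a jump curve of speed $c$, the density of $\mathfrak m$ with respect to $dr$ is $Q^c(\xi^+,\zeta^+)-Q^c(\xi^-,\zeta^-)$. We change one argument at a time.

Suppose $\xi^->\xi^+$ and $c=a(\xi^-,\xi^+)$. Then $g(u^-)=g(u^+)=:g_0$. By convexity, $g\le g_0$ on $[u^+,u^-]$ and $g\ge g_0$ outside. We claim that $Q^c(\xi^+,\zeta)\le Q^c(\xi^-,\zeta)$ for every $\zeta$.

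* If $v\ge u^-$, both sides vanish.
* If $u^+\le v<u^-$, the left side vanishes and the right side is nonnegative.
* If $v<u^+$, then $g_0-g(v)\le0$, and $\theta(\xi^+,\zeta)\le\theta(\xi^-,\zeta)$ by (11).

Suppose next that $\zeta^->\zeta^+$ and $c=a(\zeta^-,\zeta^+)$, and let $g_0=g(v^\pm)$. Then $Q^c(\xi,\zeta^+)\le Q^c(\xi,\zeta^-)$ for every $\xi$.

* If $u\le v^+$, both sides vanish.
* If $v^+<u\le v^-$, the left side is nonpositive and the right side vanishes.
* If $u>v^-$, then $g(u)-g_0\ge0$ and $\theta(\xi,\zeta^+)\ge\theta(\xi,\zeta^-)$.

The true speed of a jump of $\zeta$ differs from $a(\zeta^-,\zeta^+)$ by at most $C\eta$, and $\Gamma$ is $C$-Lipschitz in each label. So the jump part of $\mathfrak m$ is at most $C\eta|D_x\zeta|$. This includes points where both labels jump.

**Step 4: conclusion.** We have proved the two-point entropy inequality
$$D_r[\Gamma]+D_x[Q]\le C\Big(1+M+\int_I\frac\mu\tau\Big)\Gamma\,dr\,dx+C\eta\,(dr\,dx+|D_x\zeta|).$$
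The same proof applies to $\Gamma(\zeta,\xi)$, with the $\eta$-errors now in the first argument. Add the two inequalities, integrate in $x$, and apply Gronwall's lemma. By (11), the integral of $\Gamma(\xi,\zeta)+\Gamma(\zeta,\xi)$ lies between $e^{-C\max\mu}\Delta$ and $e^{C\max\mu}\Delta$. ∎

## 4. Proof of Theorem 2

**Dependence on the path.** Take regular data with constant $L$. Proposition 6 with $\mu\equiv1$ and $M=CL$ gives
$$\sup_t\|u(t)-v(t)\|_1\le C_L\big(\|u_0-v_0\|_1+\varrho_\alpha(X,Y)\big).\tag{13}$$
This uses only (A) or (B).

**Removing the dependence on $L$.** Let $X=Y$, $0<s<t\le\min(2s,1)$, and $\gamma=1/\alpha-1$. Put $J=s$ under (A), and $J=G_s'+1/L$ under (B). By Lemma 5, $J(\xi)\tilde D_x\xi\le C$ on $(s,t)\times\mathbb T$, and likewise for $\zeta$. Choose
$$\mu=s^\alpha\min(1,J/s),\qquad M=Cs^{\alpha-1}.$$
Then $\mu/\tau=\mu^{-\gamma}\le s^{\alpha-1}(1+(J/s)^{-\gamma})$. Under (B), Jensen's inequality and the substitution $u=\Phi_r(\xi)$ give
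$$\int_I(J/s)^{-\gamma}d\xi\le\frac1s\int_0^s\!\!\int_I\big(f''(\Phi_r)\,\partial_\xi\Phi_r\big)^{-\gamma}d\xi\,dr\le C.$$
In both cases, Proposition 6 yields $\Delta(t)\le e^{Cs^\alpha}\Delta(s)$.

Iterate over the intervals $[2^{-j-1}t,2^{-j}t]$. The exponents are summable, and $\Delta$ is continuous at $0$. Therefore
$$\sup_t\|u(t)-v(t)\|_1\le C\|u_0-v_0\|_1,\tag{14}$$
with $C$ independent of $L$.

For fixed smooth $X$, Kruzhkov's $L^1$ stability extends (14) to all of $\mathcal U_R$. Approximate a datum by regular data and use (13) and (14). This shows that solutions are Cauchy along any $\varrho_\alpha$-Cauchy sequence of smooth paths. The limit map inherits (13) and (14), so it is jointly continuous. ∎

## 5. Proof of Theorem 1

### 5.1 The critical estimate

Assume (B) and (2), and let $X=Y$ be smooth, with (5) holding for $\omega=\omega_*$. We prove
$$\sup_t\|u(t)-v(t)\|_1\le C\|u_0-v_0\|_1^\vartheta\quad\text{on }\mathcal U_R,\tag{15}$$
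where $\vartheta>0$ has the same dependencies as $C$. As before, it suffices to treat regular data.

Fix $0<s<t\le\min(2s,1)$ and $0<\varepsilon\le s$. Put $J=G_s'$ and $\ell=\log(e/\varepsilon)$.

**Step 1: nondegenerate labels.** Consider two solutions whose labels at time $s$ satisfy
$$\partial_x(G_s+\varepsilon\,\mathrm{id})(\xi)\le1.\tag{16}$$
By (7), this persists on $[s,t]$. Let $I'$ be a compact interval containing every $\Phi_r(I)$. Jensen's inequality, (2) and the layer-cake formula give
$$\int_I\frac{d\xi}{J+\varepsilon}\le C\int_{I'}\frac{du}{sf''(u)+\varepsilon}\le\frac{C\ell}s.$$
Choose
$$\mu=\min\big(\sqrt s,\ \ell(J+\varepsilon)/\sqrt s\big),\qquad M=\ell/\sqrt s.$$
Since $\varepsilon\le\mu=\omega_*(\tau)\le C\tau^{1/4}$, we have $\mu/\tau=\log(e/\tau)/\mu\le C\ell/\mu$. Hence $\int_I\mu/\tau\le C\ell/\sqrt s$. Proposition 6 gives
$$\Delta(t)\le e^{C\sqrt s}\varepsilon^{-\kappa}\Delta(s),\qquad\kappa=C_1\frac{t-s}{\sqrt s}\le C_1\sqrt{t-s}.\tag{17}$$
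From now on require $t-s\le h_0:=(4C_1)^{-2}$, so that $\kappa\le\frac14$.

**Step 2: approximation.** Let $\xi$ be the label of a solution started at time $0$. Then $\partial_xG_s(\xi(s))\le1$, so $\mathrm{TV}\,G_s(\xi(s))\le2$.

Let $\mathcal B_\varepsilon$ be the deterministic Burgers semigroup, which is an $L^1$ contraction. By (7) for Burgers' equation with no noise, $\mathcal B_\varepsilon\xi(s)$ satisfies (16).

By (2), $f''\ge(v-u)/C$ on at least half of any interval $[u,v]\subset I'$. Hence $G_s(z)-G_s(y)\ge s(z-y)^2/C$ for $y<z$ in $I$. The value $\mathcal B_\varepsilon\xi(s)(x)$ lies between the extremes of $\xi(s)$ on $[x-R\varepsilon,x+R\varepsilon]$. Thus
$$|\mathcal B_\varepsilon\xi(s)-\xi(s)|^2(x)\le\frac Cs\,\big|D_xG_s(\xi(s))\big|\big([x-R\varepsilon,x+R\varepsilon]\big).$$
Integrating gives $\|\mathcal B_\varepsilon\xi(s)-\xi(s)\|_1\le C\sqrt{\varepsilon/s}$.

Let $u^\varepsilon$ be the solution restarted at time $s$ from the label $\mathcal B_\varepsilon\xi(s)$. Since $X$ is smooth, $u^\varepsilon(t)\to u(t)$ as $\varepsilon\to0$. Apply (17), with parameter $2^{-j-1}\varepsilon$, to $u^{2^{-j}\varepsilon}$ and $u^{2^{-j-1}\varepsilon}$. Since $\kappa\le\frac14$, we can sum over $j\geq0$ to get
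$$\|u^\varepsilon(t)-u(t)\|_1\le C\varepsilon^{-\kappa}\sqrt{\varepsilon/s}.$$
Do the same for $v$, and apply (17) to $u^\varepsilon,v^\varepsilon$. For $\Delta=\|u-v\|_1$ this yields
$$\Delta(t)\le e^{C\sqrt s}\varepsilon^{-\kappa}\big(\Delta(s)+C\sqrt{\varepsilon/s}\big).$$

**Step 3: iteration.** Normalize $\bar\Delta=\Delta/C_2$ so that $\bar\Delta\le1$. If $\bar\Delta(s)=0$, then $\bar\Delta(t)=0$ by uniqueness. Otherwise take $\varepsilon=s^3\bar\Delta(s)^2$. Since $\kappa\le C_1\sqrt s$,
$$\bar\Delta(t)\le e^{C\sqrt s}(1+Cs)\,s^{-3\kappa}\,\bar\Delta(s)^{1-2\kappa}\le e^{Cs^{1/4}}\bar\Delta(s)^{1-2\kappa}.$$
Iterate along $t_0=t$, $t_{j+1}=\max(t_j/2,\,t_j-h_0)$. The sums $\sum t_j^{1/4}$ and $\sum\kappa_j$ are bounded uniformly in $t\le1$. So $\prod(1-2\kappa_j)\ge\vartheta>0$, and (15) follows.

### 5.2 Construction of the flow

Fix $\alpha\in(\frac13,\frac12)$. If $1/f''\in L^\gamma_{\rm loc}$ with $\gamma>1$, also require $1/\alpha-1\le\gamma$. Put
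$$W^n=W^{[\tau_n]},\qquad X^n_t=(t,\,W^n_t-W^n_0),\qquad\sigma_0=-\tfrac12\sum_k\sigma_k\partial_u\sigma_k,$$
where $\sigma_0$ is the coefficient of the time component.

For a suitable deterministic sequence $\tau_n\to0$, the $X^n$ converge almost surely in $\varrho_\alpha$, on compact intervals, to the Stratonovich lift of $(t,W)$ [FV, Chapter 15]. Let $\Omega_0$ be the set of $W$ such that, on every compact interval, $X^n$ is $\varrho_\alpha$-Cauchy and $W$ has modulus $O(\omega_*)$. By Lévy's theorem, $\Omega_0$ has full measure. It is shift invariant because mollification commutes with shifts. Mollification also preserves the modulus.

For $W\in\Omega_0$, the solution maps of (3) driven by $X^n$ satisfy (14) or (15), uniformly in $n$. They converge on regular data by (13), and hence on all of $\mathcal U_R$. Call the limit $S$. It is measurable and adapted.

Equicontinuity and the uniform $L^\infty$ bound allow us to pass to the limit in the cocycle identity for (3). They also extend the convergence and the estimates to every finite time interval.

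### 5.3 Identification with the Itô solution

Let $u_0$ be regular and let $u^n\to u$ be the solutions just constructed. For smooth $g$ write $\langle g\rangle^n_t=\int g(t,x,u^n(t,x))dx$. By (9), (6) and Taylor's formula,
$$\langle g\rangle_t^n-\langle g\rangle^n_s=\sum_{j=1}^N\langle\sigma_j\partial_ug\rangle_s^n\,(W_t^{n,j}-W_s^{n,j})+O(|t-s|^{2\alpha}),$$
uniformly in $n$. The same formula for $\sigma_j\partial_ug$ shows that the coefficients are uniformly $\alpha$-Hölder.

Take $g_k=\psi\beta'\sigma_k$. By the sewing lemma, $\sum_k\int\langle g_k\rangle^ndW^{n,k}$ differs from its compensated Riemann sum of mesh $h$ by $O(h^{3\alpha-1})$, uniformly in $n$. Each such sum converges as $n\to\infty$. So the integrals converge to the rough integral against the Stratonovich lift. The integrand is adapted, so by [FH, Chapter 5] the limit is almost surely
$$\sum_k\int\langle g_k\rangle\,dW^k+\frac12\sum_k\int\big\langle\psi\beta''\sigma_k^2+\psi\beta'\sigma_k\partial_u\sigma_k\big\rangle\,dt.$$
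The last term cancels the contribution of $\sigma_0$. Thus Kruzhkov's inequalities for $u^n$ converge to (4).

Taking $\beta(u)=u^{2p}$ and $\psi$ independent of $x$, the usual stopping and Burkholder–Davis–Gundy argument gives the moment bounds. By (F1), $u$ is the entropy solution. Continuity of $S$ and the contraction in expectation extend this to all bounded data. ∎

## 6. Proof of Theorem 3

We send a large shock through a field of small bumps. Since the flux is flat near $u_*$, the bumps do not break. Given the noise path, we arrange them so that they amplify an arbitrarily small delay of the shock.

### 6.1 The shock and the data

Translate $u_*$ to $0$. Put $c_0=\mathbf n\cdot F'(0)$ and
$$f(u)=\mathbf n\cdot(F(u)-F(0))-c_0u.$$
Solutions depending only on $t$ and $z=\mathbf n\cdot x-c_0t$ solve the one-dimensional equation with flux $f$. Note that $f(0)=f'(0)=f''(0)=0$ and $f\not\equiv0$.

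After reflecting $u$ and changing the sign of $\mathbf n$ if necessary, $f(u)/u$ takes positive values on $(0,\infty)$. By Sard's theorem it attains a positive regular value. Let $p>0$ be the first point where it does so, and rescale $\mathbf n$ to make this value $1$. Then
$$f(p)=p,\qquad f(u)<u\ \text{ on }(0,p),\qquad f'(p)>1.$$

The shock speed $A(w)=(f(p)-f(w))/(p-w)$ satisfies $A(0)=1$, $A'(0)=1/p$, and $A>1$ on $(0,p]$. The function $g=1/(A-f')$ satisfies $g(0)=1$ and $g'(0)=-1/p$. So we can fix $r\in(0,p/2)$ such that, for $|w|,|\hat w|\le r$,
$$A\ge A(w)\ \text{ on }[w,p],\qquad\tfrac12\le A(w)-f'(\hat w)\le2,\qquad g'(w)\le-\tfrac1{2p}.\tag{18}$$
The first property is Oleinik's admissibility condition for a jump from $p$ on the left to $w$ on the right. Choose $\sigma\in C_c^\infty((-p,p))$ with $\sigma(u)=u$ on $[-r,r]$.

A *tent* of width $l$ and height $\lambda$ is a function
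$$y\mapsto\pm\lambda\big(1-|2(y-y_0)/l-1|\big)^+.$$
Let $\mathcal H$ be the set of finite sums of tents with nonoverlapping supports in $[0,1]$, rational parameters, and $\lambda\le l^{1/q}$. This set is countable and bounded in $C^{1/q}$.

Fix a smooth cutoff $0\le\chi\le1$, supported in $\{|x|<\frac12\}$ and equal to $1$ on $\{|x|\le\frac14\}$. Let $\mathcal D$ consist of the periodized functions
$$\chi(x)\big(p\,\mathbf 1_{\{\mathbf n\cdot x<-D\}}+h(\mathbf n\cdot x)\big),\qquad h\in\mathcal H,\quad D\in\mathbb Q\cap[0,1].$$
By Arzelà–Ascoli, $\mathcal D$ is relatively compact in $\mathcal U_R$, where $R=\max(1,p)$. Its elements are $BV$, and their solutions take values in $[-R,R]$.

### 6.2 Explicit solutions

Let $E:[0,1]\to[1/K,K]$ be continuous or a step function, with $E(0)=1$. Call $h$ *$\varepsilon$-small* if all its tents satisfy $\lambda\le\varepsilon l^{1/q}$. Then $|h|\le\varepsilon$ and $|h|^{q-1}|h'|\le2\varepsilon^q$. Put
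$$Z(t,y)=y+\int_0^tf'(E(s)h(y))\,ds.$$
The flatness of $f$ gives $|\partial_tZ_y|\le CK^q\varepsilon^q$. Fix $\varepsilon=\varepsilon(K)\le1$ so small that
$$|Eh|\le r,\qquad|\partial_tZ_y|\le\tfrac12,\qquad\tfrac12\le Z_y\le\tfrac32.\tag{19}$$

Define $w$ by $w(t,Z(t,y))=E(t)h(y)$. For fixed $h$, it is Lipschitz in $z$, uniformly in $E$. So the equation
$$\gamma'=A(w(t,\gamma)),\qquad\gamma(0)=-D,$$
has a unique solution. Set $V=p$ for $z<\gamma(t)$, and $V=w$ for $z>\gamma(t)$. If $E$ converges uniformly, then $V$ converges in $L^1_{\rm loc}$, uniformly in $t$.

By (18), $V$ is an exact solution in two cases.

* If $E=e^{X-X_0}$ with $X$ smooth, $V$ is the planar Kruzhkov solution of (3).
* If $E$ is the step function sampling $e^{W_t-t/2}$ on a grid, $V$ is the planar splitting approximation. Indeed, each noise step fixes $p$ and multiplies the small state by the ratio of consecutive values of $E$.

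By finite speed of propagation, there is a deterministic $t_*\in(0,1)$ such that the cutoff has no effect on $\{|x|<\frac18\}$ for $t\le t_*$, in either case.

Now use (F2), continuity in time, and the countability of $\mathcal D$ and of $K\in\mathbb N$. Almost surely, whenever $E_t=e^{W_t-t/2}$ stays in $[1/K,K]$ and $h$ is $\varepsilon(K)$-small, the Itô solution satisfies
$$u(t,x)=V(t,\mathbf n\cdot x-c_0t)\qquad\text{for }|x|<\tfrac18,\ t\le t_*.\tag{20}$$
In part 2, the solutions driven by $X^n$ converge on this ball to the same expression with $E=e^B$. It remains to prove that $V$ is unstable. In part 1 we put $H=\frac12$ and $B=W$, so that $H+1/q<1$ in both parts.

### 6.3 Roughness of the noise

**Lemma 7.** *Let $0<\delta<1$, and let $E$ be either of these two processes. Almost surely there is $c>0$ such that, for all sufficiently small $D>0$ and all $t\in[0,1]$, some $t'\in[t,t+D^{1-\delta}]$ satisfies $|E(t'+D)-E(t')|\ge cD^H$.*

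*Proof.* In the moving-average representation of $B$, the increment $B_{t+D}-B_t$, conditioned on the past at time $t$, is Gaussian with variance $c_HD^{2H}$. Its absolute value therefore exceeds $2D^H$ with conditional probability at least some $c_H'>0$.

So the probability that $\lfloor D^{-\delta}/2\rfloor$ consecutive increments all fail to do this is at most $(1-c_H')^{\lfloor D^{-\delta}/2\rfloor}$. Apply this bound to all $t\in[0,1]$ and $D\in[2^{-k-1},2^{-k}]$ on the grid $2^{-3k}\mathbb Z$, and use Borel–Cantelli.

Since $B$ is $H/2$-Hölder, passing from the grid to arbitrary $t,D$ costs $O(2^{-3kH/2})=o(D^H)$. The drift contributes $O(D)=o(D^H)$. Finally, the exponential is bi-Lipschitz on bounded sets. ∎

Fix $\delta>0$ so small that
$$\nu:=H+\frac{1+\delta}q<1-2\delta.$$
Fix a path $E$ satisfying Lemma 7 and Hölder of every order below $H$. Then fix $K$ and $\varepsilon(K)$. Constants below may depend on this path.

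### 6.4 Amplifying a delay

Let $T(y)$ be the time at which the shock meets the characteristic from $y$, so that $\gamma(T(y))=Z(T(y),y)$. By (18), the crossing is transversal. As long as $T<1$, and away from the corners of $h$, differentiation gives
$$T'(y)=Z_y(T,y)\,g\big(E(T)h(y)\big)\in[\tfrac14,3].\tag{21}$$
On intervals where $h=0$, we have $T'=1$. Adding a tent supported to the right of a point does not change $T$ up to that point.

We compare two shocks with the same $h$, started at $0$ and at $-D_0$. Their crossing times satisfy $T_1(0)=0$ and $T_2(0)=D_0$.

Fix $t\in(0,t_*]$. We shall choose a small $D_*>0$, independent of $D_0$, and construct $h$ for each rational $D_0\in(0,D_*)$. Start with $y_0=0$. Suppose $h$ has been constructed up to $y_k$, and that the delay
$$D=D_k:=T_2(y_k)-T_1(y_k)$$
lies in $(0,D_*)$.

**Waiting.** Continue with $h=0$, which leaves the delay unchanged. By Lemma 7 and continuity, there is a rational $y'\in[y_k,y_k+2D^{1-\delta}]$ at which
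$$e(y):=E(T_2(y))-E(T_1(y))$$
satisfies $|e(y')|\ge cD^H/2$.

**Adding a tent.** Choose rational numbers
$$l\in[\tfrac12D^{1+\delta},D^{1+\delta}],\qquad\lambda\in[\tfrac12\varepsilon l^{1/q},\varepsilon l^{1/q}].$$
On $[y',y'+l]$ place a tent of height $\lambda$, with sign opposite to $e(y')$. Put $y_{k+1}=y'+l$.

Across the tent, each $T_i$ changes by at most $3l$. Choose $H'<H$ with $H'(1+\delta)>H$. Then $e$ changes by $O(l^{H'})=o(D^H)$. So, if $D_*$ is small, throughout the tent $e$ keeps its sign, $|e|\ge cD^H/4$, and $|T_2-T_1|\le2D$. By (18), (19) and (21),
$$\begin{aligned}(T_2-T_1)'={}&Z_y(T_1,y)\big[g(E(T_2)h)-g(E(T_1)h)\big]\\&+\big[Z_y(T_2,y)-Z_y(T_1,y)\big]g(E(T_2)h)\\\ge{}&\frac{|h|\,|e|}{4p}-2D .\end{aligned}$$
Now $\int|h|=\lambda l/2$ over the tent, and $\lambda D^H\ge c'D^\nu$ with $\nu<1$. Integrating, we obtain for small $D_*$
$$D_k+c''D_k^{1+\delta+\nu}\le D_{k+1}\le2D_k,\qquad y_{k+1}-y_k\le3D_k^{1-\delta}.\tag{22}$$

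**Total length.** Stop at the first index with $D_k\ge D_*$. By (22), at most $C2^{j(\delta+\nu)}$ steps have $D_k\in[2^{-j-1},2^{-j})$. So the construction is finite, and its endpoint $\bar y$ satisfies
$$\bar y\le C\sum_{j:\,2^{-j-1}<D_*}2^{-j(1-2\delta-\nu)}\le CD_*^{1-2\delta-\nu},$$
uniformly in $D_0$. The same bound applies to every initial part of the construction, including its next step. Also $T_i(y)\le D_*+3y$.

Hence we can choose $D_*$ so small that the whole construction takes place in $y\in[0,1]$ and before time $t$. The resulting $h$ belongs to $\mathcal H$ and is $\varepsilon$-small.

**Conclusion.** At time $t$, both shocks have absorbed all the tents. Thus
$$V_i(t)=p\,\mathbf 1_{\{z<\gamma_i(t)\}},\qquad\gamma_i(t)=\bar y+t-T_i(\bar y)\in[0,2t],$$
and $\gamma_1(t)-\gamma_2(t)\ge D_*$.

Decrease the deterministic $t_*$, if necessary, so that the planes $\mathbf n\cdot x-c_0t=z$, for $0\le z\le2t$, pass within $\frac1{16}$ of the origin. By (20), the two solutions then satisfy
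$$\|u_1(t)-u_2(t)\|_{L^1(|x|<1/8)}\ge c\,D_*,\qquad\|u_1(0)-u_2(0)\|_1\le CD_0 .$$
In part 2, the same holds for the limits on this ball. Since $D_0$ is arbitrarily small and $D_*$ is fixed, uniform continuity on $\mathcal D$ fails.

A continuous flow would be uniformly continuous on the compact closure of $\mathcal D$. It would also agree almost surely with the Itô solutions on the countable set $\mathcal D$. So no continuous flow exists. Likewise, a continuous extension as in Theorem 2, evaluated at $B$ with $\alpha<H<1-1/q$, would give a uniformly continuous limit map. This proves both parts. ∎

## References

[AC] *A stochastic flow for the stochastic Allen–Cahn equation with multiplicative noise*, arXiv:2608.23540.

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[BLY] A. Bressan, T.-P. Liu, T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, *Arch. Ration. Mech. Anal.* 149 (1999).

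[BM] I. H. Biswas, A. K. Majee, Stochastic conservation laws: weak-in-time formulation and strong entropy condition, *J. Funct. Anal.* 267 (2014).

[BVW] C. Bauzet, G. Vallet, P. Wittbold, The Cauchy problem for conservation laws with a multiplicative stochastic perturbation, *J. Hyperbolic Differ. Equ.* 9 (2012).

[CDK] G.-Q. Chen, Q. Ding, K. H. Karlsen, On nonlinear stochastic balance laws, *Arch. Ration. Mech. Anal.* 204 (2012).

[D] C. M. Dafermos, Generalized characteristics and the structure of solutions of hyperbolic conservation laws, *Indiana Univ. Math. J.* 26 (1977).

[DV] A. Debussche, J. Vovelle, Scalar conservation laws with stochastic forcing, *J. Funct. Anal.* 259 (2010); revised version arXiv:1001.5415.

[EKMS] W. E, K. Khanin, A. Mazel, Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, *Ann. of Math.* 151 (2000).

[FeG] B. Fehrman, B. Gess, Well-posedness of nonlinear diffusion equations with nonlinear, conservative noise, *Arch. Ration. Mech. Anal.* 233 (2019); Path-by-path well-posedness of nonlinear diffusion equations with multiplicative noise, arXiv:1807.04230.

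[FG] P. K. Friz, B. Gess, Stochastic scalar conservation laws driven by rough paths, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 33 (2016).

[FH] P. K. Friz, M. Hairer, *A Course on Rough Paths*, 2nd ed., Springer, 2020.

[FN] J. Feng, D. Nualart, Stochastic scalar conservation laws, *J. Funct. Anal.* 255 (2008).

[FV] P. K. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge, 2010.

[GS] B. Gess, P. E. Souganidis, Scalar conservation laws with multiple rough fluxes, arXiv:1406.2978.

[Ho] M. Hofmanová, Scalar conservation laws with rough flux and stochastic forcing, *Stoch. PDE Anal. Comput.* 4 (2016).

[Ki] *A pathwise solution theory and quenched regularity for kinetic equations driven by rough signals*, arXiv:2612.02125.

[KS] K. H. Karlsen, E. B. Storrøsten, Analysis of a splitting method for stochastic balance laws, *IMA J. Numer. Anal.* 38 (2018), arXiv:1601.02428; On stochastic conservation laws and Malliavin calculus, *J. Funct. Anal.* 272 (2017).

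[LPS] P.-L. Lions, B. Perthame, P. E. Souganidis, Scalar conservation laws with rough (stochastic) fluxes, *Stoch. PDE Anal. Comput.* 1 (2013).

[Mo] S.-E. A. Mohammed, Nonlinear flows of stochastic linear delay equations, *Stochastics* 17 (1986).

[SS] B. Saussereau, I. L. Stoica, Scalar conservation laws with fractional stochastic forcing: existence, uniqueness and invariant measure, *Stochastic Process. Appl.* 122 (2012).
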